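\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}

\newcommand{\A}{\mathbb A}
\renewcommand{\P}{\mathbb P}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\E}{\mathbb E}
\newcommand{\N}{\mathbb N}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\kk}{\Bbbk}
\newcommand{\eps}{\varepsilon}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\ord}{ord}

\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{introcor}[introthm]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rmk}{Remark}
\numberwithin{equation}{section}

\title[DMM conjecture for regular polynomial maps]{The dynamical Manin--Mumford conjecture for all regular polynomial maps of the plane}
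\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In characteristic $0$, an irreducible curve containing infinitely many preperiodic points of a regular polynomial endomorphism of $\A^2$ is preperiodic. No condition at infinity is needed, and over number fields the Bogomolov form of the statement holds too. We obtain the same conclusions for a curve in $\A^N$ as soon as one of its points at infinity avoids the cycles of large multiplicity.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

An endomorphism $f$ of a projective variety is polarized if $f^*L\simeq L^{\otimes d}$ with $L$ ample and $d\ge2$. S.-W. Zhang~\cite{Zh} conjectured that, in characteristic $0$, a subvariety in which the preperiodic points of $f$ are Zariski dense must be preperiodic. This is the dynamical Manin--Mumford conjecture. Over a number field, replacing preperiodic points by points of small canonical height gives the dynamical Bogomolov conjecture. Counterexamples built from elliptic curves later led to amended formulations~\cite{GTZ,GT}.

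The known cases include abelian varieties~\cite{Ra}, split maps of $(\P^1)^n$~\cite{GNY,MSW} and lifts of Frobenius~\cite{XieF}. For regular polynomial maps of the plane, Dujardin, Favre and Ruggiero~\cite{DFR} predicted that Zhang's statement holds with no exception. They proved it for curves having a point at infinity which is not eventually superattracting, and studied the local dynamics of the remaining case in~\cite{DFR2}. More recently, Gauthier and Taflin~\cite{GaTa} obtained uniform results for a general pair made of a map and a curve, and Gauthier and Y.~Zhang~\cite{GZ} solved the analogous problem for H\'enon maps. Here we prove the prediction of~\cite{DFR} in full, and we extend a large part of it to all dimensions.

\medskip

Let $\kk$ be an algebraically closed field of characteristic $0$, and let $N\ge2$. A polynomial map $f\colon\A^N_\kk\to\A^N_\kk$ of degree $d\ge 2$ is \emph{regular} if it extends to an endomorphism of $\P^N_\kk$. We then write $f_\infty$ for its restriction to the hyperplane at infinity $H_\infty$.

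\begin{introthm}\label{A}
Let $f$ be a regular polynomial endomorphism of $\A^2_\kk$ of degree $d\ge2$. An irreducible curve $C\subset\A^2_\kk$ containing infinitely many preperiodic points of $f$ is preperiodic.
\end{introthm}

In other words, Zhang's conjecture holds for every endomorphism of $\P^2$ with a totally invariant line.

Our second result requires a definition. Let $R$ be an endomorphism of degree $d$ of a projective space, and let $q$ be a preperiodic point. Pick a periodic point $q'$ in its orbit, of period $\nu$, and let $e$ be the multiplicity of $R^\nu$ at $q'$, that is, the colength of the ideal $(R^\nu)^*\mathfrak m_{q'}$ in the local ring at $q'$. We say that $q$ has \emph{small multiplicity} if $e<d^\nu$. On $\P^1$ this only excludes the exceptional points of $R$, of which there are at most two.

\begin{introthm}\label{B}
Let $f$ be a regular polynomial endomorphism of $\A^N_\kk$ of degree $d\ge2$, and let $C\subset \A^N_\kk$ be an irreducible curve containing infinitely many preperiodic points. Then all points of $\overline C\cap H_\infty$ are preperiodic under $f_\infty$. If one of them has small multiplicity, then $C$ is preperiodic.
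\end{introthm}

The main theorem of~\cite{DFR} is the case $N=2$, $e=1$.

\begin{rmk}
Over $\Qb$, both theorems remain true if $C$ only contains a sequence of distinct points whose canonical height tends to $0$, see Theorem~\ref{main}. In particular the dynamical Bogomolov conjecture holds for all regular polynomial maps of $\A^2$.
\end{rmk}

\begin{introcor}
If all periodic points of $f_\infty$ have small multiplicity, then every irreducible curve of $\A^N_\kk$ containing infinitely many preperiodic points is preperiodic.
\end{introcor}

This is the hypothesis under which Yang and Zheng~\cite[Theorem~1.4]{YZ} prove the dynamical Mordell--Lang conjecture for curves.

\medskip

We begin, as in~\cite{DFR}, over a number field. Zhang's inequality shows that each local Green function is harmonic on the part of $C$ where it is positive. In Section~\ref{s1} we turn this into bounds, at all places, for the leading coefficients at infinity of regular functions on $C$.

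Section~\ref{s2} is geometric. Consider a branch of $C$ at a point at infinity of small multiplicity, and the order $\ell_n$ to which the direction of $f^n$ is constant along this branch. Either $\ell_n$ is comparable to $d^n$, or it is exponentially smaller, in which case we say that the branch escapes. For superattracting germs in the plane this dichotomy appears in~\cite{DFR2}. If the branch does not escape, a dimension count shows that $C$ is preperiodic. A closely related count is used for backward orbits of curves in~\cite[Proposition~1.6]{YZ}. When $N=2$ and $C$ meets $H_\infty$ only at exceptional points, we replace the degree by a weighted degree. The use of such weights goes back to Favre--Jonsson~\cite{FJ} and Xie~\cite{XieD}.

The main step, in Section~\ref{s3}, is to show that no branch escapes. Our model is Fatou's remark that a bounded holomorphic function on the disk with integer coefficients is a polynomial, because these coefficients are square summable (see also~\cite{Ca}). In our setting square summability yields only a small gain for each iterate of $f$. We multiply these gains by using many consecutive iterates as independent variables, and reach a contradiction with the product formula. The tools come from Diophantine approximation: a determinant of leading coefficients as in the slope method~\cite{Bo}, and polynomials in many variables with many small derivatives as in Roth's theorem.

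Section~\ref{s4} passes to arbitrary fields by specialization, along the lines of~\cite[\S4]{DFR}.

\begin{rmk}
Two cases are not settled here. One is that of curves in $\A^N$, $N\ge3$, none of whose points at infinity has small multiplicity. The other is that of endomorphisms of $\P^2$ no iterate of which has a totally invariant line.
\end{rmk}

\section{Dynamical heights and leading coefficients}\label{s1}

Throughout the paper $f$ is a regular polynomial endomorphism of $\A^N$ of degree $d\geq 2$, and $C\subset\A^N$ is an irreducible curve. This section contains the arithmetic input of the proof, namely Lemmas~\ref{lead} and~\ref{brown}.

\subsection{Branches at infinity}
Let $\iota\colon\widehat C\to\overline C\subset\P^N$ be the normalization. Denote by $p_i$, $i\in I$, the points of $\iota^{-1}(H_\infty)$, and by $C^\circ$ their complement. Let $\mu_i$ be the multiplicity of $p_i$ in $\iota^*H_\infty$, so that $\sum\mu_i=\deg C$. Fix a rational function $t_i$ with a simple zero at $p_i$. For a rational function $\varphi$ on $\widehat C$, put
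\[
\ord_i\varphi=\mu_i^{-1}\ord_{p_i}\varphi,\qquad \delta_i(\varphi)=-\ord_i\varphi,\qquad \delta(\varphi)=\max_i\delta_i(\varphi).
\]
For a tuple of functions, $\ord_i$ is the minimum and $\delta_i$ the maximum over the components. When $\mu_i\tau$ is an integer, $L_{\tau,i}(\varphi)$ is the coefficient of $t_i^{-\mu_i\tau}$ in the expansion of $\varphi$ at $p_i$.

We view polynomials on $\A^N$ as functions on $C^\circ$. For a polynomial $F$ and a nonzero regular function $\varphi$ on $C^\circ$ we have
\begin{equation}\label{bezout}
\delta(F\circ f^n)\le d^n\deg F,\qquad \sum_i\mu_i\delta_i(\varphi)\ge0 .
\end{equation}

\subsection{Green functions}
In the rest of this section $\kk=\Qb$, and all the above data are defined over a number field $K$. For a place $v$ of $K$, let $\C_v$ be the completed algebraic closure of $K_v$, and let $n_v=[K_v:\Q_v]/[K:\Q]$. A subscript $v$ on a variety denotes its analytification over $\C_v$, in the sense of Berkovich when $v$ is finite. For potential theory on Berkovich curves we refer to~\cite{Th}.

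The Green function $g_v=\lim d^{-n}\log^+\|f^n\|_v$ is continuous and nonnegative on $\A^N_v$, and $g_v\circ f=d\,g_v$. The set $\{g_v=0\}$ is compact, and it is the unit polydisk for almost all $v$. The functions $g_v$ define the canonical metric on $\mathcal O(1)$, in which an equation $z_0$ of $H_\infty$ has norm $e^{-g_v}$. This metric is adelic, continuous and semipositive. Its height $h_f$ is nonnegative and vanishes exactly at preperiodic points, see~\cite{Zh,CL}.

We say that $C$ is \emph{small} if it contains a sequence of distinct points along which $h_f\to0$. For $N=2$ the next statement is essentially~\cite[Proposition~1.7]{DFR}, and the proof is the same.

\begin{prop}\label{harm}
Assume that $C$ is small. For every $v$, the set $\{g_v=0\}\subset C^\circ_v$ is nonempty and $g_v$ is harmonic outside it. The function $g_v+\mu_i\log|t_i|_v$ extends harmonically across $p_i$. Its value $\kappa_{i,v}$ at $p_i$ is zero for almost all $v$, and $\sum_v n_v\kappa_{i,v}=0$.
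\end{prop}

\begin{proof}
The section $t_i^{-\mu_i}\iota^*z_0$ is regular and nonzero at $p_i$, and its norm there is $e^{-\kappa_{i,v}}$. Hence $\kappa_{i,v}$ is well defined, it vanishes for almost all $v$, and $\sum n_v\kappa_{i,v}=h_f(\iota(p_i))$. The curvature $\lambda_v$ of the metric on $\widehat C_v$ is a positive measure of mass $\deg C$. It does not charge the $p_i$, and it is the Laplacian of $g_v$ on $C^\circ_v$. The height of $\overline C$ is given by
\[
h_f(\overline C)=\sum_i\mu_i\,h_f(\iota(p_i))+\sum_vn_v\int g_v\,d\lambda_v ,
\]
see~\cite[\S3.1]{CL}. By Zhang's inequality~\cite[Theorem~1.10]{Zh}, it is at most $2\deg C$ times the essential minimum of $h_f$ on $C$, which is $0$. All terms on the right are nonnegative, so they all vanish. In particular $\lambda_v$ is carried by $\{g_v=0\}$.
\end{proof}

\subsection{Leading coefficients}
From now on in this section $C$ is small. Let $\Omega_v$ be the complement of $\{g_v=0\}$ in $\widehat C_v$. For a regular function $\varphi$ on $C^\circ$ with coefficients in $\C_v$, let $\|\varphi\|_v$ be the maximum of $|\varphi|_v$ on $\{g_v=0\}\subset C_v^\circ$.

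\begin{lem}\label{lead}
If $\delta(\varphi)\le\tau$, then $|\varphi|_v\le\|\varphi\|_v\,e^{\tau g_v}$ on $\Omega_v\cap C^\circ_v$. If moreover $\mu_i\tau$ is an integer, then
\[
\log|L_{\tau,i}(\varphi)|_v-\tau\kappa_{i,v}\le\log\|\varphi\|_v .
\]
\end{lem}

\begin{proof}
Assume $\varphi\neq0$. Near each $p_j$, the function $\log|\varphi|_v-\tau g_v$ is the sum of a harmonic function and a nonnegative multiple of $\log|t_j|_v$. It is therefore subharmonic on $\Omega_v$. Its value at $p_i$ is the left-hand side above, and it is at most $\log\|\varphi\|_v$ on $\partial\Omega_v$. We conclude by the maximum principle.
\end{proof}

\subsection{An Archimedean refinement}\label{arch}
Fix an Archimedean place $v_0$. The component of $\Omega_{v_0}$ containing $p_i$ is not compact, and it carries the nonconstant positive superharmonic function $g_{v_0}$. So it has a universal covering map $\pi_i$ defined on the unit disk $\D$, with $\pi_i(0)=p_i$. Since the $\mu_j$ are integers, there is a holomorphic function $B_i$ on $\D$ such that $|B_i|=\exp(-g_{v_0}\circ\pi_i)$.

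Run a Brownian motion in $\D$ starting from $0$. For $s>0$, let $\zeta_i(s)$ be its position at the first time when $|B_i|=e^{-s}$. Almost surely this happens before the path reaches $\partial\D$. Indeed, after a time change its image under $\pi_i$ is the Brownian motion of a noncompact hyperbolic surface, so it leaves the compact set $\{g_{v_0}\ge s\}$. We write $\E$ for the expectation.

\begin{lem}\label{brown}
Let $0<s<s'$.
\begin{enumerate}
\item If $\delta(\varphi)\le\tau$ and $\mu_i\tau$ is an integer, then
\[\log|L_{\tau,i}(\varphi)|_{v_0}-\tau\kappa_{i,v_0}\le\E\log|\varphi(\pi_i(\zeta_i(s)))|_{v_0}-\tau s .\]
\item If $U$ is a bounded holomorphic map from $\D$ to a Hermitian space, then
\[
\E\|U(\zeta_i(s))-U(\zeta_i(s'))\|^2=\E\|U(\zeta_i(s))\|^2-\E\|U(\zeta_i(s'))\|^2 .
\]
\end{enumerate}
\end{lem}

\begin{proof}
The function $(\log|\varphi|_{v_0}-\tau g_{v_0})\circ\pi_i$ is subharmonic and bounded above, so (1) follows from optional stopping. Along the path $U$ is a bounded martingale, and the level $s'$ is reached before the level $s$. Thus (2) is the orthogonality of martingale increments.
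\end{proof}

\section{Frames at infinity and local estimates}\label{s2}

In this section $\kk$ is arbitrary, and we make no assumption on the preperiodic points of $C$.

\subsection{Frames}
The following notion lets us treat the usual degree and weighted degrees together.

\begin{defi}
A \emph{frame} for $(f,C)$ consists of a polynomial map $Z\colon\A^N\to\A^{r+1}$, a homogeneous map $R\colon\A^{r+1}\to\A^{r+1}$ of degree $d$ with $R^{-1}(0)=\{0\}$, an integer $\theta\ge1$ and a number $\omega>0$. Writing $Z_n=Z\circ f^n$, we require each $i\in I$ to be of one of two types:
\begin{itemize}
\item \emph{dominant}: $\delta_i(Z_n)=\theta d^n$ and $\delta_i(Z_{n+1}-R(Z_n))\le\theta d^{n+1}-\omega d^n$ for all $n\ge0$;
\item \emph{negligible}: $\delta_i(Z_n)\le(\theta-\omega)d^n$ for all $n\ge0$.
\end{itemize}
\end{defi}

In the \emph{standard frame}, $Z$ is the identity, $R$ is the part of degree $d$ of $f$, and $\theta=\omega=1$. All indices are then dominant.

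We also write $R$ for the induced endomorphism of $\P^r$. If $i$ is dominant, let $q_{i,n}\in\P^r$ be the value at $p_i$ of the map $[Z_n]\colon\widehat C\to\P^r$. Then $q_{i,n+1}=R(q_{i,n})$. In linear coordinates where $q_{i,n}=[1:0:\dots:0]$ we can write $Z_n=Z_n^0\cdot(1,x_{i,n})$, with $\delta_i(Z_n^0)=\theta d^n$ and $\ord_ix_{i,n}>0$. An induction on $j\geq0$ gives
\begin{equation}\label{approx}
Z_{n+j}=(Z_n^0)^{d^j}\big(R^j(1,x_{i,n})+\text{terms with }\ord_i\ge\omega d^n\big).
\end{equation}
We set
\[
\ell_{i,n}=\min\{\ord_ix_{i,n},\ \omega d^n\}>0 .
\]
This does not depend on the chosen coordinates. By~\eqref{approx} it is nondecreasing in $n$.

\subsection{Weighted frames in the plane}
Recall that a point is exceptional for a rational map if its backward orbit is finite. For a monic polynomial $\rho$ of degree $d$, a point $\xi\neq\infty$ is exceptional if and only if $\rho(X)=(X-\xi)^d+\xi$.

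\begin{lem}\label{weighted}
Let $N=2$. Assume that $f(C)\ne C$, and that $f_\infty^{-1}(p)=\{p\}$ for every $p\in\overline C\cap H_\infty$. Then, in suitable affine coordinates $(z,w)$, there is a frame with
\[
Z=(z^\theta,\,z^{\theta-a}w^b),\qquad\omega=1/b,
\]
where $a<b$ are coprime integers and $b\ge1$, such that $q_{i,0}$ is not exceptional for $R$ for some dominant $i$.
\end{lem}

We call the frame constructed below the \emph{weighted frame}.

\begin{proof}
Write $f=(P,Q)$. Choose coordinates in which $\overline C\cap H_\infty$ is $\{[1:0]\}$ or $\{[1:0],[0:1]\}$. Let $I_1$ and $I_2$ be the sets of branches at $[1:0]$ and at $[0:1]$. After rescaling, $\deg(Q-w^d)<d$ and the coefficient of $z^d$ in $P$ is $1$. If $I_2\neq\emptyset$, then also $\deg(P-z^d)<d$. If $Q=(w-\xi)^d+\xi$ for some $\xi$, we translate $w$ so that $Q=w^d$.

Let $\sigma$ be the maximum of $j/(d-k)$ over the monomials $z^jw^k$ of $Q-w^d$. Thus $\sigma\in[0,1)$, or $Q=w^d$ and $\sigma=-\infty$. For $i\in I_1$ we have $\delta_i(z)=1>\delta_i(w)$. Put
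\[
\lambda=\max\Big\{\sigma,\ \max_{i\in I_1}\delta_i(w)\Big\}<1 .
\]
If $\lambda$ were $-\infty$, then $C$ would be the invariant line $\{w=0\}$. So we may write $\lambda=a/b$ in lowest terms.

Give weight $1$ to $z$ and weight $\lambda$ to $w$. The part of top weight of $P$ is $z^d$. The part of top weight $Q_*$ of $Q$ has weight $\lambda d$ and contains $w^d$. Hence
\[
Q_*^b=z^{ad}\rho(w^b/z^a)
\]
for a monic polynomial $\rho$ of degree $d$. Put $R(X_0,X_1)=(X_0^d,X_0^d\rho(X_1/X_0))$, and take $Z$ as in the statement with $\theta>|a|$. Then $Z\circ f-R(Z)$ has weight at most $\theta d-1/b$.

Let $i\in I_1$. By induction, $\delta_i(z\circ f^n)=d^n$ and $\delta_i(w\circ f^n)\le\lambda d^n$. So $\delta_i(F\circ f^n)$ is at most $d^n$ times the weight of $F$, and $i$ is dominant.

Choose $\lambda'\in[1-1/d,1)$ such that $\delta_i(z)\le\lambda'$ for all $i\in I_2$. For such $i$ we get $\delta_i(z\circ f^n)\le\lambda'd^n$ by induction, whence $\delta_i(Z_n)\le(\lambda'\theta+|a|+b)d^n$. So these indices are negligible if $\theta$ is large.

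For $i\in I_1$, the point $q_{i,0}$ is the value of $w^b/z^a$ at $p_i$, which is finite. It remains to find one that is not exceptional for $\rho$.
\begin{itemize}
\item If $\lambda>\sigma$, then $\rho=X^d$, and $q_{i,0}\ne0$ for any $i\in I_1$ with $\delta_i(w)=\lambda$.
\item If $\lambda=\sigma=0$, then $Q$ depends only on $w$ and $\rho=Q$. It has no finite exceptional point by our normalization.
\item If $\lambda=\sigma>0$, then $b\ge2$ and $Q_*\ne w^d$. Hence $\rho=X^kS(X)^b$ with $S$ nonconstant and $S(0)\ne0$. A root of $S$ is a critical point of $\rho$ which is not fixed. So $\rho$ is not of the form $(X-\xi)^d+\xi$, and it has no finite exceptional point.\qedhere
\end{itemize}
\end{proof}

\subsection{Escaping branches}
Fix a frame and a dominant index $i$ such that $q_{i,0}$ is preperiodic and has small multiplicity. Choose $n_0$ and $\nu$ such that $q=q_{i,n_0}$ is fixed by $R^\nu$, with multiplicity $e<d^\nu$. We say that the branch $p_i$ \emph{escapes} if
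\begin{equation}\label{esc}
e\,\ell_{i,n}<\omega d^n\quad\text{for some }n\in n_0+\nu\N .
\end{equation}

\begin{lem}\label{slow}
If $p_i$ escapes, then $\ell_{i,n}=O(\gamma^n)$ with $\gamma=e^{1/\nu}<d$.
\end{lem}

\begin{proof}
Take $n$ as in~\eqref{esc}, so that $\ell_{i,n}=\ord_ix_{i,n}$. Read $R^\nu$ in an affine chart centered at $q$. Its components generate an ideal of colength $e$, which therefore contains $\mathfrak m_q^e$. It follows that $\ord_iR^\nu(x_{i,n})\le e\,\ell_{i,n}<\omega d^n$, and~\eqref{approx} yields $\ell_{i,n+\nu}\le e\,\ell_{i,n}$. In particular~\eqref{esc} holds for $n+\nu$. We conclude by induction and monotonicity.
\end{proof}

\begin{prop}\label{trap}
Assume that the frame is the standard or the weighted one. If $p_i$ does not escape, then $C$ is preperiodic.
\end{prop}

\begin{proof}
We introduce variables $u=(u_1,\dots,u_{N-1})$ and $y$. For the standard frame, assume $q=[1:0:\dots:0]$ and set
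\[
(z_1,\dots,z_N)=y^{-1}(1,u),\qquad\varpi(u)=(1,u),\qquad b=1 .
\]
In this case all coordinates have weight $1$. For the weighted frame, write $q=[1:\xi^b]$ and set
\[
(z,w)=\big(y^{-b},(\xi+u)y^{-a}\big),\qquad\varpi(u)=\big(1,(\xi+u)^b\big).
\]
In both cases $y^{b\theta}Z=\varpi(u)$, and $[\varpi]$ is a germ of multiplicity at most $b$ sending $0$ to $q$. A polynomial of degree at most $D$ becomes an element of $y^{-bD}\kk[u,y]$.

For $n\in n_0+\nu\N$, the germ of $f^n\circ\iota$ at $p_i$ lifts to an arc $(u_n,y_n)$ with coordinates in $\kk[[t_i^{1/b}]]$, centered at the origin, and $\ord_iy_n=\omega d^n$. In the weighted case, $y_n$ is a $b$-th root of $1/(z\circ f^n)$. It can be chosen so that $u_n(0)=0$ because $a$ and $b$ are coprime.

Let $j$ be a multiple of $\nu$. The part of top weight of $Z\circ f^j$ is $R^j(Z)$, so
\[
y^{b\theta d^j}\,Z\circ f^j\equiv R^j(\varpi(u))\pmod y .
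\]
Thus the affine coordinates $\chi$ of $[Z\circ f^j]$ centered at $q$ belong to $\kk[[u,y]]$, and the ideal $(\chi,y)$ has colength at most $be^{j/\nu}$. The ideal $J=(\chi,y^{d^j})$ then has colength at most $be^{j/\nu}d^j$. Moreover $\chi(u_n,y_n)=x_{i,n+j}$. Since $p_i$ does not escape, we obtain
\[
\ord_iG(u_n,y_n)\ge\omega d^{n+j}/e\qquad\text{for all }G\in J\text{ and }n\in n_0+\nu\N .
\]

Put $D=\lfloor\omega d^j/(2e\deg C)\rfloor$. Let $F$ be a polynomial of degree at most $D$ with $y^{bD}F\in J$. For all $n\in n_0+\nu\N$ we have
\[
\sum_{k\in I}\mu_k\delta_k(F\circ f^n)\le d^n\big(D\deg C-\omega d^j/e\big)<0 .
\]
By~\eqref{bezout}, $F$ vanishes on the Zariski closure $Y$ of the union of the curves $f^n(C)$, $n\in n_0+\nu\N$. So the restrictions to $Y$ of the polynomials of degree at most $D$ form a space of dimension at most $be^{j/\nu}d^j$. This is $o(D^2)$ as $j\to\infty$. Hence $\dim Y=1$, and $C$ is preperiodic.
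\end{proof}

\section{Proof of Theorems~\ref{A} and~\ref{B} over a number field}\label{s3}

Over $\Qb$ we prove the following stronger statement.

\begin{thm}\label{main}
Let $f$ be a regular polynomial endomorphism of $\A^N$ defined over $\Qb$. Let $C\subset\A^N$ be an irreducible curve containing a sequence of distinct algebraic points along which $h_f\to0$. Then the points of $\overline C\cap H_\infty$ are preperiodic. If $N=2$, or if one of these points has small multiplicity, then $C$ is preperiodic.
\end{thm}

It is a consequence of the next proposition.

\begin{prop}\label{key}
Assume that $C$ is small. For any frame and any dominant index $i$:
\begin{enumerate}
\item the point $q_{i,0}$ is preperiodic under $R$;
\item there is no $\gamma<d$ such that $\ell_{i,n}=O(\gamma^n)$.
\end{enumerate}
\end{prop}

\begin{proof}[Proof of Theorem~\ref{main}]
Use the standard frame first. By (1), the points at infinity of $C$ are preperiodic. If one of them has small multiplicity, a branch at this point does not escape, by (2) and Lemma~\ref{slow}. Then $C$ is preperiodic by Proposition~\ref{trap}.

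In the remaining case $N=2$ and all points at infinity of $C$ are exceptional. Replace $f$ by $f^2$, so that they are fixed. Either $f(C)=C$, or Lemma~\ref{weighted} provides a weighted frame and a dominant $i$ for which $q_{i,0}$ is not exceptional. By (1) this point is preperiodic, so it has small multiplicity, and we conclude as before.
\end{proof}

The rest of this section proves Proposition~\ref{key}. Enlarge $K$ so that the frame is defined over $K$. Since $\{g_v=0\}\subset\A^N_v$ is compact and forward invariant, there are constants $A_v\ge1$, equal to $1$ for almost all $v$, such that
\begin{equation}\label{Av}
\text{every component }\varphi\text{ of every }Z_n\text{ satisfies }\|\varphi\|_v\le A_v .
\end{equation}
The vector $L_{\theta d^n,i}(Z_n)\in K^{r+1}$ represents $q_{i,n}$. Apply Lemma~\ref{lead} to its components and sum over $v$, using $\sum n_v\kappa_{i,v}=0$. We find that the Weil height of $q_{i,n}$ is at most $\sum n_v\log A_v$. Northcott's theorem then gives (1).

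\subsection{Choice of scales}
We prove (2) by contradiction. Let $\ell_n$ be the minimum of $\ell_{i,n}$ over all dominant $i$. This sequence is nondecreasing, and we assume that
\begin{equation}\label{hyp}
\ell_n=O\big(d^{(1-4\eps)n}\big)\quad\text{for some }\eps\in(0,1/4).
\end{equation}
With the notation of \S\ref{arch}, put
\[
U_{i,j}=B_i^{\theta d^j}\cdot Z_j\circ\pi_i,\qquad\psi_j(s)=\sum_{i\in I}\E\|U_{i,j}(\zeta_i(s))\|^2 .
\]
By Lemma~\ref{lead}, the components of $U_{i,j}$ are holomorphic on $\D$ and bounded by $A_{v_0}$. So $0\le\psi_j\le c_0$ for a constant $c_0$ independent of $j$. By Lemma~\ref{brown}(2), each $\psi_j$ is nonincreasing.

The next lemma finds two distant levels between which a long block of iterates hardly moves.

\begin{lem}\label{scales}
Let $\eta'>0$. There are arbitrarily large integers $m$ for which infinitely many $n$ satisfy
\begin{equation}\label{gap}
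\sum_{j=n}^{n+m-1}\big(\psi_j(s)-\psi_j(s')\big)\le\eta'm,\qquad\text{where }\ s=\frac1{\ell_nd^m},\quad s'=\frac1{\ell_nd^{(1-2\eps)m}} .
\end{equation}
\end{lem}

\begin{proof}
Put $b_j(m)=\psi_j(\ell_j^{-1}d^{-m})-\psi_j(\ell_j^{-1}d^{-\eps m})\ge0$. Take an integer $k\ge2c_0/(\eps\eta')$, and integers $m_1,\dots,m_k$ with $m_1$ as large as we wish and $\eps m_{l+1}\ge m_l$. By monotonicity, $\sum_lb_j(m_l)\le c_0$ for every $j$. Hence there is $m\in\{m_1,\dots,m_k\}$ such that
\[
\sum_{j<J}b_j(m)\le c_0J/k\le\eps\eta'J/2
\]
for infinitely many multiples $J$ of $m_1\cdots m_k$.

Cut $[0,J)$ into blocks $[n,n+m)$. The proportion of blocks on which $\sum b_j(m)>\eta'm$ is at most $\eps/2$. By~\eqref{hyp}, the proportion of blocks with $\ell_{n+m}>\ell_nd^{(1-3\eps)m}$ is at most $\frac{1-4\eps}{1-3\eps}+o(1)\le1-\eps+o(1)$ as $J\to\infty$. So infinitely many blocks are of neither kind. For $j$ in such a block we have
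\[
\ell_jd^{\eps m}\le1/s'<1/s\le\ell_jd^m,
\]
hence $\psi_j(s)-\psi_j(s')\le b_j(m)$, and~\eqref{gap} follows.
\end{proof}

We now fix the parameters, in the following order.
\begin{itemize}
\item An integer $\Delta\geq1$ such that every form of degree at least $\Delta$ lies in the ideal generated by the components of $R$.
\item A number $\beta\in(0,1)$ such that, for all $m$, there are at most $d^{\eps m/2}$ multi-indices $\alpha\in\N^{(r+1)m}$ with $|\alpha|\le\beta m$. It exists because their number is at most $t^{-\beta m}(1-t)^{-(r+1)m}$ for every $t\in(0,1)$.
\item A number $\eta\in(0,1)$, which will be taken small at the end.
\item A large $m$, and then a large $n$, given by Lemma~\ref{scales} for $\eta'=\eta^2/(4r+4)$.
\end{itemize}
The constants $c_1,c_2,\dots$ below do not depend on $\eta$, $m$ or $n$. With $s,s'$ as in~\eqref{gap}, put
\[
W=m^2/s',\qquad H=2\lceil d^{\eps m}\rceil W .
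\]
By our choice of $m$ and $n$ and by~\eqref{hyp}, we may assume that
\begin{equation}\label{sizes}
\ell_n<W<H\le\ell_nd^{m-1}\le\omega d^n,\qquad 4|I|\le d^{\eps m/2},\qquad m\ge\log(1/\eta).
\end{equation}
In particular $Hs\le1$.

\subsection{Auxiliary polynomials}
We consider polynomials in $m$ blocks of $r+1$ variables. If $\Psi$ is multihomogeneous of multidegree $(\Delta_0,\dots,\Delta_{m-1})$, we put
\[
\wt\Psi=\Psi(Z_n,\dots,Z_{n+m-1}),\qquad\tau(\Psi)=\theta\sum_j\Delta_jd^{n+j} .
\]
Then $\wt\Psi$ is a regular function on $C^\circ$, and $\delta(\wt\Psi)\le\tau(\Psi)$. Let $\tau_*$ be the value of $\tau$ in multidegree $(\Delta,\dots,\Delta)$.

\begin{lem}\label{aux}
There are $M\ge1$ distinct monomials $\Phi_1,\dots,\Phi_M$ of multidegree $(\Delta,\dots,\Delta)$ whose span $V$ over $K$ has the following properties.
\begin{enumerate}
\item Every nonzero $\Phi\in V$ satisfies $\delta(\wt\Phi)>\tau_*-H$.
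\item Let $V'$ be the subspace of those $\Phi\in V$ such that $\delta(\wt{\partial^\alpha\Phi})\le\tau(\partial^\alpha\Phi)-W$ for all $|\alpha|\le\beta m$. Then $V'$ has codimension at most $M/4$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $i$ be dominant. For $T>0$, let $\mathcal Q_i(T)$ be the quotient of the polynomial ring $K[x]$ in $r$ variables by the ideal $\{G:\ord_iG(x_{i,n})\ge T\}$. Its dimension is the number of values less than $T$ taken by $\ord_iG(x_{i,n})$. In the coordinates of~\eqref{approx}, put
\[
\Psi^\flat(x)=\Psi\big((1,x),R(1,x),\dots,R^{m-1}(1,x)\big).
\]
For $T\le\omega d^n$, it follows from~\eqref{approx} that
\begin{equation}\label{flat}
\delta_i(\wt\Psi)\le\tau(\Psi)-T\iff\Psi^\flat=0\text{ in }\mathcal Q_i(T).
\end{equation}

Choose a dominant $i$ for which $M_0=\dim\mathcal Q_i(W)$ is largest. Since $\ell_n<W\le\omega d^n$, we have $M_0\ge2$, and so $\ord_ix_{i,n}<W$. Some power $G_0$ of a coordinate therefore satisfies $W\le\ord_iG_0(x_{i,n})\le2W$. Take $M_0$ polynomials with distinct orders less than $W$, and multiply them by $G_0^k$ for $0\le k<\lceil d^{\eps m}\rceil$. The resulting orders are distinct and less than $H$. Thus
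\[
\dim\mathcal Q_i(H)\ge M:=\lceil d^{\eps m}\rceil M_0 .
\]

Let $\mathcal S_k$ be the space of forms of degree $k$ on $\A^{r+1}$. The choice of $\Delta$ gives $\mathcal S_{\Delta+dk}=\mathcal S_\Delta\cdot R^*\mathcal S_k$ for all $k\geq0$. By induction on $m$, every polynomial in $x$ of degree at most $D=\Delta(1+d+\dots+d^{m-1})$ equals $\Psi^\flat$ for some $\Psi$ of multidegree $(\Delta,\dots,\Delta)$. These polynomials span $\mathcal Q_i(H)$, because $H\le D\ell_n$. So we can choose monomials $\Phi_1,\dots,\Phi_M$ such that the $\Phi_l^\flat$ are linearly independent in $\mathcal Q_i(H)$. Now (1) follows from~\eqref{flat}.

For (2), fix $\alpha$ with $|\alpha|\le\beta m$. At a dominant index, the required inequality amounts to at most $M_0$ linear conditions, by~\eqref{flat}. At a negligible index it always holds, since the multidegree of $\partial^\alpha\Phi$ is nonzero and $W\le\omega d^n$. The codimension of $V'$ is thus at most $|I|M_0d^{\eps m/2}\le M/4$.
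\end{proof}

Counting monomials, we also see that $\log M\le c_1m$.

\subsection{The determinant of leading coefficients}
List the linear forms $\Phi\mapsto L_{\tau,i}(\wt\Phi)$, for $i\in I$ and $\tau\le\tau_*$, by nonincreasing values of $\tau$. Put $V_1=V$. For $k=1,\dots,M$, let $L_k$ be the first form in the list that does not vanish on $V_k$, let $(\tau_k,i_k)$ be its label, and put $V_{k+1}=V_k\cap\ker L_k$. By construction and by Lemma~\ref{aux}(1),
\begin{equation}\label{pivot}
\delta(\wt\Phi)\le\tau_k\ \text{ for all }\Phi\in V_k\otimes\C_v,\qquad\text{and}\qquad\tau_k>\tau_*-H .
\end{equation}
The determinant $\Lambda=\det\big(L_k(\Phi_l)\big)_{k,l}$ belongs to $K^\times$. Set
\[
\Lambda_v=\log|\Lambda|_v-\sum_k\tau_k\kappa_{i_k,v}.
\]
The product formula and Proposition~\ref{harm} give $\sum_vn_v\Lambda_v=0$.

At each place $v$, there is a basis $(\Psi_k)$ of $V\otimes\C_v$ with $\Psi_k\in V_k\otimes\C_v$, obtained from $(\Phi_l)$ by a matrix which is unitary if $v$ is Archimedean, and invertible over the ring of integers of $\C_v$ if $v$ is finite. The matrix of the forms $L_k$ in this basis is triangular. So Lemma~\ref{lead} and~\eqref{pivot} give $\Lambda_v\le\sum_k\log\|\wt\Psi_k\|_v$. By~\eqref{Av}, $\|\wt\Psi_k\|_v$ is at most $A_v^{\Delta m}$ if $v$ is finite, and at most $MA_v^{\Delta m}$ otherwise. Summing over $v\ne v_0$, we obtain
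\begin{equation}\label{lower}
\Lambda_{v_0}\ge-c_2\,mM .
\end{equation}

\subsection{The gain at the Archimedean place}
We now work at $v_0$ and contradict~\eqref{lower}. Take $M$ independent Brownian paths. Let $\zeta_k=\zeta_{i_k}(s)$ and $\zeta'_k=\zeta_{i_k}(s')$ be read on the $k$-th path, and put $a_k=\pi_{i_k}(\zeta_k)$. Define two vectors in $\C^{(r+1)m}$ by
\[
\mathbf u_k=\big(U_{i_k,j}(\zeta_k)\big)_{n\le j<n+m},\qquad\mathbf u'_k=\big(U_{i_k,j}(\zeta'_k)\big)_{n\le j<n+m}.
\]

\begin{lem}\label{jensen}
We have $\Lambda_{v_0}\le\E\log\big|\det\big(\Phi_l(\mathbf u_k)\big)_{k,l}\big|+M$.
\end{lem}

\begin{proof}
Let $\mathcal D_k$ be the determinant whose $j$-th row is $(L_j(\Phi_l))_l$ for $j\le k$, and $(\wt\Phi_l(a_j))_l$ for $j>k$. Thus $\mathcal D_M=\Lambda$. Freeze $a_{k+1},\dots,a_M$, and expand $\mathcal D_{k-1}$ along its $k$-th row. We get $\mathcal D_{k-1}=\wt\Phi(a_k)$, where $\Phi\in V\otimes\C$ does not depend on $a_k$ and $L_k(\Phi)=\mathcal D_k$. For $j<k$, the number $L_j(\Phi)$ is a determinant with two equal rows, so $\Phi\in V_k\otimes\C$. By~\eqref{pivot} and Lemma~\ref{brown}(1),
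\[
\E\log|\mathcal D_k|-\tau_k\kappa_{i_k,v_0}\le\E\log|\mathcal D_{k-1}|-\tau_ks .
\]
Chaining these inequalities gives $\Lambda_{v_0}\le\E\log|\mathcal D_0|-s\sum\tau_k$. By homogeneity, $|\mathcal D_0|=e^{M\tau_*s}|\det(\Phi_l(\mathbf u_k))|$. Finally $s\sum(\tau_*-\tau_k)\le MHs\le M$.
\end{proof}

Say that $k$ is \emph{good} if the $\ell^1$ norm of $\mathbf u_k-\mathbf u_k'$ is at most $\eta m$. By Lemma~\ref{brown}(2), \eqref{gap} and the Cauchy--Schwarz inequality, the expectation of this norm is at most $m\sqrt{(r+1)\eta'}=\eta m/2$. By Markov's inequality, the number $G$ of good indices satisfies $\E G\ge M/2$.

\begin{lem}\label{taylor}
Let $\Phi\in V\otimes\C$ have coefficients of modulus at most $1$. Then $|\Phi(\mathbf u_k)|\le c_3^m$ for all $k$. If $\Phi\in V'\otimes\C$ and $k$ is good, then $|\Phi(\mathbf u_k)|\le c_3^m\eta^{\beta m}$.
\end{lem}

\begin{proof}
Put $\Phi_\alpha=\partial^\alpha\Phi/\alpha!$. By the Cauchy estimates, all the $\Phi_\alpha$ are bounded by $c_4^m$ on the polydisk of radius $A_{v_0}$. This gives the first claim, and also $\|\wt{\Phi_\alpha}\|_{v_0}\le c_4^m$.

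Now let $\Phi\in V'\otimes\C$ and $|\alpha|\le\beta m$. Apply Lemma~\ref{lead} with $\tau=\tau(\Phi_\alpha)-W$ at the point $\pi_{i_k}(\zeta_k')$, where $g_{v_0}=s'$. By homogeneity we get
\[
|\Phi_\alpha(\mathbf u_k')|\le c_4^me^{-Ws'}=c_4^me^{-m^2}\le c_4^m\eta^{\beta m}.
\]
Together with the bound $c_4^m$ for $|\alpha|>\beta m$, this shows that $|\Phi_\alpha(\mathbf u'_k)|\le c_4^m\eta^{\beta m-|\alpha|}$ for every $\alpha$. Write $h=\mathbf u_k-\mathbf u_k'$. Since $\Phi$ has degree at most $\Delta$ in each variable, Taylor's formula gives
\[
|\Phi(\mathbf u_k)|\le c_4^m\eta^{\beta m}\prod_j\big(1+|h_j|/\eta\big)^\Delta .
\]
If $k$ is good, the product is at most $\exp(\Delta m)$.
\end{proof}

A unitary change of the basis $(\Phi_l)$ does not affect $|\det(\Phi_l(\mathbf u_k))|$. By Lemma~\ref{aux}(2), we can choose it so that all but at most $M/4$ of the new basis vectors lie in $V'\otimes\C$. Expand the determinant as a sum of $M!$ products. In each product, at least $G-M/4$ factors come from a good row and from a column in $V'\otimes\C$. Hence
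\[
\big|\det\big(\Phi_l(\mathbf u_k)\big)\big|\le M!\;c_3^{mM}\,\eta^{\beta m(G-M/4)} .
\]
Recall that $\log M!\le c_1mM$ and $\E G\ge M/2$. Lemma~\ref{jensen} and~\eqref{lower} now give
\[
-c_2\le\frac{\Lambda_{v_0}}{mM}\le c_5+\frac\beta4\log\eta .
\]
This is false for small $\eta$, and Proposition~\ref{key} is proved.\qed

\section{Proof of Theorems~\ref{A} and~\ref{B} over an arbitrary field}\label{s4}

We now let $\kk$ be arbitrary, and assume that $C$ contains infinitely many preperiodic points. Proposition~\ref{trap} holds over $\kk$, so we only need to show that the points $q_{i,0}$ are preperiodic and that no branch escapes. Both properties can be tested after specialization.

Below, $S$ is a smooth irreducible variety over $\Qb$, and all families of endomorphisms have degree $d\geq2$. The first lemma is~\cite[Proposition~4.1]{DFR}. It is stated there for $N=2$, so we recall the argument.

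\begin{lem}\label{keep}
Let $f$ be a family of endomorphisms of $\P^N$ over $S$, and let $\mathcal P$ be an infinite set of preperiodic points of the geometric generic fiber. For all $s\in S(\Qb)$ in a dense Zariski open set, $\mathcal P$ has infinitely many specializations at $s$.
\end{lem}

\begin{proof}
For $s\in S(\Qb)$, choose a place of the algebraic closure of $\Qb(S)$ centered at $s$, with residue field $\Qb$. It defines a specialization map which commutes with $f$. The number of fixed points of $f^n$ specializing to a given point is at most the multiplicity of that point as a fixed point of $f_s^n$. By the Shub--Sullivan theorem~\cite{SS}, this multiplicity is bounded independently of $n$. So specialization is finite-to-one on periodic points. This settles the case where the orbits of the points of $\mathcal P$ reach infinitely many cycles.

Otherwise, some cycle $\Gamma$ is reached by points of $\mathcal P$ after arbitrarily long times. Shrink $S$ so that $\Gamma$ and $f^{-1}(\Gamma)\setminus\Gamma$ have disjoint closures. Specialization then preserves the time needed to reach $\Gamma$, and the result follows.
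\end{proof}

The second lemma plays the role of~\cite[Proposition~4.3]{DFR}. We use the following theorem~\cite{Fa,Hu}: if $F$ is a finite extension of $\Q_p$, the periods of the $F$-rational periodic points of endomorphisms of $\P^r_F$ with good reduction are bounded in terms of $F$ and $r$ only.

\begin{lem}\label{marked}
Let $R$ be a family of endomorphisms of $\P^r$ over $S$, and let $q\colon S\to\P^r$ be a morphism. If $q(s)$ is preperiodic under $R_s$ for all $s\in S(\Qb)$, then $q$ is preperiodic under $R$.
\end{lem}

\begin{proof}
Pick $s_1\in S(\Qb)$. Let $F$ be the completion of a number field of definition of all the data, at a finite place where $R_{s_1}$ has good reduction. Then $R_s$ has good reduction for all $s$ in a neighborhood $\mathcal U$ of $s_1$ in $S(F)$. So there is $\nu\geq1$ such that, for $s\in\mathcal U$, every $F$-rational periodic point of $R_s$ is fixed by $R_s^\nu$. Since $S$ is smooth, the algebraic points of any nonempty open subset of $\mathcal U$ are Zariski dense in $S$.

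The reduced subscheme $\Pi=\{R^{2\nu}=R^\nu\}$ of $\P^r_S$ is finite over $S$, hence \'etale over a dense open subset. Choose an algebraic point $s_0\in\mathcal U$ in this subset, and $n$ such that $x_0=R^n_{s_0}(q(s_0))$ is periodic. Let $\mathcal B\subset\P^r(F)$ be a small ball around $x_0$. For $s$ close to $s_0$, it contains $R_s^n(q(s))$ and at most one point of $\Pi_s$. Moreover $R_s^\nu(\mathcal B)\subset\mathcal B$, because maps with good reduction are $1$-Lipschitz.

If such an $s$ is algebraic, the $R_s^\nu$-orbit of $R_s^n(q(s))$ stays in $\mathcal B$ and ends at a fixed point. This orbit is a single point, since otherwise its last two points would both lie in $\Pi_s\cap\mathcal B$. Thus $R^{n+\nu}(q)=R^n(q)$ on a Zariski dense subset of $S$, hence everywhere.
\end{proof}

\begin{prop}\label{key2}
Consider the standard or the weighted frame, and a dominant index $i$. Then $q_{i,0}$ is preperiodic under $R$. If it has small multiplicity, then $p_i$ does not escape.
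\end{prop}

\begin{proof}
The map $f$, the curve $\widehat C$, the map $\iota$, the $p_j$, the $t_j$ and the frame are defined over a finitely generated $\Qb$-subalgebra of $\kk$. Let $S$ be its spectrum. After shrinking $S$, we may assume that it is smooth and that the following holds for every $s\in S(\Qb)$:
\begin{itemize}
\item $f_s$ is regular of degree $d$, and $R_s^{-1}(0)=\{0\}$;
\item $\widehat C_s$ is the normalization of the closure of an irreducible curve $C_s$, whose branches at infinity are the $p_j(s)$, with local parameters $t_j$;
\item the affine coordinates have the same orders at $p_j(s)$ as at $p_j$;
\item $C_s$ contains infinitely many preperiodic points (Lemma~\ref{keep}), so it is small.
\end{itemize}
The frame specializes to a frame for $(f_s,C_s)$ with the same dominant indices. For the weighted frame, this is because the verification in Lemma~\ref{weighted} only uses the numbers $\delta_j(z)$, $\delta_j(w)$ and upper bounds on degrees and weights.

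By Proposition~\ref{key}(1), the point $q_{i,0}(s)$ is preperiodic for all $s\in S(\Qb)$. So $q_{i,0}$ is preperiodic by Lemma~\ref{marked}.

Suppose that it has small multiplicity and that~\eqref{esc} holds for some $n$. For $s$ in a dense open set, the multiplicity $e$ and this single number $\ell_{i,n}$ are unchanged by specialization. Then $p_i(s)$ escapes for $(f_s,C_s)$. By Lemma~\ref{slow}, this contradicts Proposition~\ref{key}(2).
\end{proof}

\begin{proof}[End of the proof of Theorems~\ref{A} and~\ref{B}]
Theorem~\ref{B} follows from Propositions~\ref{key2} and~\ref{trap}, applied to the standard frame. It implies Theorem~\ref{A} unless all points of $\overline C\cap H_\infty$ are exceptional for $f_\infty$. In that case we replace $f$ by $f^2$. If $f(C)\neq C$, Lemma~\ref{weighted} gives a weighted frame and a dominant $i$ for which $q_{i,0}$ is not exceptional. By Proposition~\ref{key2} this point is preperiodic, hence of small multiplicity, and $p_i$ does not escape. So $C$ is preperiodic by Proposition~\ref{trap}.
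\end{proof}

\begin{thebibliography}{99}

\bibitem{Bo} J.-B. Bost, \emph{Algebraic leaves of algebraic foliations over number fields}, Publ. Math. IH\'ES 93 (2001), 161--221.

\bibitem{Ca} D. G. Cantor, \emph{Power series with integral coefficients}, Bull. Amer. Math. Soc. 69 (1963), 362--366.

\bibitem{CL} A. Chambert-Loir, \emph{Heights and measures on analytic spaces. A survey of recent results, and some remarks}, London Math. Soc. Lecture Note Ser. 384 (2011), 1--50.

\bibitem{DFR} R. Dujardin, C. Favre and M. Ruggiero, \emph{On the dynamical Manin--Mumford conjecture for plane polynomial maps}, arXiv:2312.14817.

\bibitem{DFR2} R. Dujardin, C. Favre and M. Ruggiero, \emph{Polynomial skew products with small relative degree}, arXiv:2507.09197.

\bibitem{Fa} N. Fakhruddin, \emph{Boundedness results for periodic points on algebraic varieties}, Proc. Indian Acad. Sci. Math. Sci. 111 (2001), 173--178.

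\bibitem{FJ} C. Favre and M. Jonsson, \emph{Dynamical compactifications of $\mathbf C^2$}, Ann. of Math. 173 (2011), 211--249.

\bibitem{GaTa} T. Gauthier and J. Taflin, \emph{Sparsity and uniformity in dynamical Manin--Mumford problems}, arXiv:2610.15169.

\bibitem{GZ} T. Gauthier and Y. Zhang, \emph{The dynamical Manin--Mumford conjecture for automorphisms of H\'enon type}, arXiv:2611.28843.

\bibitem{GNY} D. Ghioca, K. D. Nguyen and H. Ye, \emph{The dynamical Manin--Mumford conjecture and the dynamical Bogomolov conjecture for endomorphisms of $(\P^1)^n$}, Compos. Math. 154 (2018), 1441--1472.

\bibitem{GT} D. Ghioca and T. J. Tucker, \emph{A reformulation of the dynamical Manin--Mumford conjecture}, Bull. Aust. Math. Soc. 103 (2021), 154--161.

\bibitem{GTZ} D. Ghioca, T. J. Tucker and S.-W. Zhang, \emph{Towards a dynamical Manin--Mumford conjecture}, Int. Math. Res. Not. (2011), no. 22, 5109--5122.

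\bibitem{Hu} B. Hutz, \emph{Good reduction of periodic points on projective varieties}, Illinois J. Math. 53 (2009), 1109--1126.

\bibitem{MSW} N. M. Mavraki, H. Schmidt and R. Wilms, \emph{Height coincidences in products of the projective line}, Math. Z. 304 (2023).

\bibitem{Ra} M. Raynaud, \emph{Sous-vari\'et\'es d'une vari\'et\'e ab\'elienne et points de torsion}, in Arithmetic and Geometry I, Progr. Math. 35 (1983), 327--352.

\bibitem{SS} M. Shub and D. Sullivan, \emph{A remark on the Lefschetz fixed point formula for differentiable maps}, Topology 13 (1974), 189--191.

\bibitem{Th} A. Thuillier, \emph{Th\'eorie du potentiel sur les courbes en g\'eom\'etrie analytique non archim\'edienne. Applications \`a la th\'eorie d'Arakelov}, thesis, Universit\'e de Rennes 1, 2005.

\bibitem{XieD} J. Xie, \emph{The dynamical Mordell--Lang conjecture for polynomial endomorphisms of the affine plane}, Ast\'erisque 394 (2017).

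\bibitem{XieF} J. Xie, \emph{Algebraic dynamics of the lifts of Frobenius}, Algebra Number Theory 12 (2018), 1715--1748.

\bibitem{YZ} S. Yang and A. Zheng, \emph{On the DML(1) property for regular endomorphisms of affine spaces: multiplicities of points at infinity}, arXiv:2610.05850.

\bibitem{Zh} S.-W. Zhang, \emph{Small points and adelic metrics}, J. Algebraic Geom. 4 (1995), 281--300.

\end{thebibliography}

\end{document}
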